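\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\colim}{colim}

\begin{document}

\title{A polynomial bound in Nishida's nilpotence theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nishida proved that every element $x$ of the $n$-th stable stem, $n>0$, is nilpotent. We show that the order of nilpotence is bounded by a polynomial in $n$. At a fixed prime, $x^N=0$ for some $N=O(n^{15}\log^3 n)$. The same $N$ works for every homogeneous element of the ideal generated by the first $n$ stems in any $E_\infty$ ring spectrum. Over $\C$, it follows that inverting a motivic class of stem $n>0$ kills a power of $\tau$ whose exponent is polynomial in $n$.

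The proof factors a power of $x$ through the transfer of a subgroup of the normalizer of a maximal torus in $U(M)$. This uses a skeleton whose dimension is linear in $M$, while the transfer is null in a range which is quadratic in $M$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Setting}

Over $\C$, the $p$-complete motivic sphere carries a class $\tau\in\pi_{0,-1}$. Gheorghe \cite{Ghe} proved that its cofiber $C\tau$ is an $E_\infty$ ring spectrum whose homotopy ring is the $E_2$-page of the classical Adams--Novikov spectral sequence, and the category of cellular $C\tau$-modules is algebraic \cite{GWX,Pst}. Many motivic classes, beginning with $\eta$, are not nilpotent. However, as observed in the introduction of \cite{Ghe}, every class $b$ of nonzero stem satisfies a relation $\tau^a b^N=0$. Such relations measure how far motivic periodicity is from being algebraic, and one would like to know how large $a$ and $N$ have to be.

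This is a classical question. The relation is the motivic form of Nishida's theorem \cite{Nis} that every $x\in\pi_nS$ with $n>0$ is nilpotent. For elements of prime order, Nishida's bound on the order of nilpotence is linear in $n$. For general elements his argument uses James periodicity and gives a bound exponential in $n$; see also \cite[Chapter II]{BMMS}. We know of no better published bound for general elements. The nilpotence theorem \cite{DHS} implies that the $E_\infty$-page of the Adams--Novikov spectral sequence has a sublinear vanishing curve. Hopkins and Smith conjectured that this curve grows like $n^{1/2+o(1)}$. As Burklund points out \cite[Section 2]{Bur}, this would imply that $x^{N}=0$ for $N=n^{1+o(1)}$.

Our main result is that the growth is at most polynomial. For a prime $p$ and $n\ge1$, put
\[
N_p(n)=\left\lceil C_0\,p^{19}\,n^{15}\,(1+\log n)^3\right\rceil ,
\]
where $C_0$ is an absolute constant fixed in Section \ref{sec:final}.

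\begin{thm}\label{thm:main}
Let $n>0$. Every $x\in\pi_nS_{(p)}$ satisfies $x^{N_p(n)}=0$. Consequently there is an integer $C_1$ such that $x^{C_1n^{35}}=0$ for every $n>0$ and every $x\in\pi_nS$.
\end{thm}

The order of $x$ plays no role in the proof, and we obtain a uniform statement for all $E_\infty$ ring spectra.

\begin{thm}\label{thm:general}
Let $X$ be a connected finite pointed complex of dimension at most $n$. Let $g\colon\Sigma^\infty X\to S_{(p)}$ be a map whose composite with the unit of $MU_{(p)}$ is null. If $A$ is a $p$-local $E_\infty$ ring spectrum, then every homogeneous element $x$ in the image of
\[
g_*\colon \widetilde A_*(X)\longrightarrow\pi_*A
\]
satisfies $x^{N_p(n)}=0$.
\end{thm}

Taking $X$ to be a wedge of spheres, this applies to every homogeneous element of the ideal of $\pi_*A$ generated by $\pi_1S,\dots,\pi_nS$. The bound depends neither on the degree of the element nor on the number of terms needed to express it. The motivic consequence is the following.

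\begin{cor}\label{cor:motivic}
Let $b\in\pi_{n,w}$ be a class in the $p$-complete motivic stable stems over $\C$, with $n>0$, and let $N=N_p(n)$. Then $\tau^{nN}b^N=0$. In particular $\tau^{nN}$ is null on $S^{0,0}[b^{-1}]$.
\end{cor}

We do not reach the exponent $1+o(1)$, and we do not prove the Hopkins--Smith conjecture. Remark \ref{rem:loss} explains where the exponent $15$ comes from.

\subsection{The Method and Earlier Work}

A compact Lie group $G$ has a transfer $\lambda_G\colon BG^{\ad}\to S$. We ask which power of $x$ is in its image, and which skeleton of $BG^{\ad}$ is needed. The argument has three steps.

\begin{enumerate}
\item By the Kahn--Priddy theorem \cite{KP}, $x$ is in the image of the transfer for $C_p$. Extended powers propagate this property to iterated wreath products. For a wreath product on $M$ letters, both the power of $x$ and the dimension of the skeleton are linear in $M$.
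\item A power of $x$ is in the image of the transfer for the circle $\T$, with polynomial bounds. This is the only step where $MU$ is used.
\item Let $\Pi$ be a Sylow $p$-subgroup of $\Sigma_M$. The transfer for $\T\wr\Pi$ factors through the transfer for $U(M)$. It is therefore null below dimension $\dim U(M)=M^2$.
\end{enumerate}
For large $M$ the quadratic range in (3) contains the linear skeleton provided by (1) and (2), so a power of $x$ vanishes.

The combination of extended powers with the Kahn--Priddy theorem is Nishida's. The relation between surjectivity of transfers and vanishing of Tate constructions was developed by Kuhn \cite{Kuhn} and Clausen--Mathew \cite{CM}. Step (3) is a twisted form of the Becker--Gottlieb argument with the normalizer of a maximal torus \cite{BG}. Step (2) uses Jeff Smith's idempotents and the vanishing lines they produce \cite{HS}, \cite[Appendix C]{Rav92}. Kuhn and Lloyd \cite{KL} earlier combined these idempotents with fixed point theory. Nilpotence in general $H_\infty$ rings was studied by Mathew, Naumann and Noel \cite{MNN}, by reduction to \cite{DHS}. We use neither \cite{DHS} nor Nishida's theorem. What is new here is the comparison of the two rates of growth, and the effective factorization through the circle transfer which makes it applicable.

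\subsection{The Role of the Prime}

The proof is the same at all primes. The dependence on $p$ is polynomial, and this is what allows us to assemble the primes in Theorem \ref{thm:main}.

\subsection{Organization}\mbox{}

\noindent\textbf{Section \ref{sec:background}.} We recall transfers and define what it means for a group to be split by powers of $x$.

\smallskip
\noindent\textbf{Section \ref{sec:wreath}.} We treat wreath products and the unitary group, and reduce the problem to the circle.

\smallskip
\noindent\textbf{Section \ref{sec:circle}.} We construct a relation between $x$ and an Euler class, and use it to split the circle.

\smallskip
\noindent\textbf{Section \ref{sec:final}.} We collect the estimates and prove the results stated above.

\section{Notation and Background on Transfers}\label{sec:background}

\subsection{Conventions}

Until Section \ref{sec:final}, spectra are $p$-local and $S$ is the $p$-local sphere. We omit $\Sigma^\infty$ from the notation. A finite spectrum has \emph{dimension at most $\sigma$} if it can be built from cells of dimension at most $\sigma$.

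We use equivariant spectra as in \cite{LMS}. Maps out of free complexes, and fixed points of free spectra, depend only on the underlying spectra with group action. For a representation $U$, the \emph{Euler class} $a_U$ is the second map in the cofiber sequence
\[
S(U)_+\longrightarrow S^0\xrightarrow{\ a_U\ }S^U .
\]
We write $L$ for the standard character of the circle $\T$, $L^m$ for its $m$-th tensor power, and $kL$ for the sum of $k$ copies of $L$. The real regular representation of $C_p$ is $\rho$. For a finite group $C$ we choose $EC$ with finite skeleta $EC^{(s)}$.

\subsection{Transfers}

For a compact Lie group $G$, the Adams isomorphism identifies $(EG_+)^G$ with the Thom spectrum $BG^{\ad}$ of the adjoint representation. The \emph{transfer} is the restriction to the trivial group
\[
\lambda_G\colon BG^{\ad}\simeq (EG_+)^G\longrightarrow EG_+\simeq S .
\]
We use two standard properties. First, if $H\subseteq G$ is a closed subgroup, then $\lambda_G$ factors through $\lambda_H$. Second, $B(G\wr C_p)^{\ad}\simeq((BG^{\ad})^{\wedge p})_{hC_p}$, and $\lambda_{G\wr C_p}$ is the composite
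\begin{equation}\label{eq:wreath}
\big((BG^{\ad})^{\wedge p}\big)_{hC_p}\xrightarrow{\ \mathrm{tr}\ }(BG^{\ad})^{\wedge p}\xrightarrow{\ \lambda_G^{\wedge p}\ }S .
\end{equation}
Here $\mathrm{tr}\colon Z_{hC_p}\to Z$ is the usual transfer, which is natural in the spectrum $Z$ with $C_p$-action.

\begin{thm}[Kahn--Priddy \cite{KP}]\label{thm:KP}
If $X$ is a connected finite pointed complex, then every stable map $X\to S$ factors through $\lambda_{C_p}$.
\end{thm}

\subsection{Split Groups}

Throughout Sections \ref{sec:background}--\ref{sec:circle} we fix $n\ge1$, $X$, $g$, $A$ and $x$ as in Theorem \ref{thm:general}. We assume that the degree $\delta$ of $x$ is even. Groups act trivially on $A$.

\begin{defn}
A compact Lie group $G$ is \emph{$(\sigma,e)$-split} if there are a finite spectrum $J$ of dimension at most $\sigma$, a map $J\to BG^{\ad}$, and a class $h\in A_{e\delta}(J)$ whose image under $\lambda_G$ is $x^e$.
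\end{defn}

This property is preserved when $\sigma$ or $e$ is increased, and it passes to closed subgroups. The trivial group is $(0,0)$-split. By Theorem \ref{thm:KP} and cellular approximation, $g$ factors through the $n$-skeleton of $BC_{p+}$. We can therefore fix a class
\begin{equation}\label{eq:h0}
h_0\in A_\delta\big(EC_p^{(n)}/C_p\big)\qquad\text{with}\qquad \lambda_{C_p}(h_0)=x .
\end{equation}

\section{Wreath Products and the Unitary Group}\label{sec:wreath}

\subsection{A Thom Class}

The $p$-th power of a class of degree $e\delta$ is an equivariant map out of $S^{e\delta\rho}$. The following lemma removes this twist on a skeleton. It is important that the cost does not depend on $e$.

\begin{lemma}\label{lem:thom}
Let $r=2n+2$. For every $e\ge0$ there is a $C_p$-map
\[
\nu\colon \big(EC_p^{(n+1)}\big)_+\wedge S^{(pe+r)\delta}\longrightarrow S^{e\delta\rho}\wedge A
\]
whose restriction to a point of $EC_p^{(n+1)}$ is $x^r$.
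\end{lemma}

\begin{proof}
Let $R=\bigvee_{j\ge0}D_j(S^\delta)$ be the free $E_\infty$ ring spectrum on a class $z$ of degree $\delta$, and let $R\to A$ send $z$ to $x$. The $p$-th power of $z$ is a $C_p$-map $S^{\delta\rho}\to R$ with underlying class $z^p$. It induces an equivalence
\[
S^{\delta\rho}\wedge R[z^{-1}]\longrightarrow R[z^{-1}]
\]
of $R[z^{-1}]$-modules with $C_p$-action. Take the inverse of its $e$-th power and multiply by $z^{pe}$. We obtain a $C_p$-map $S^{e\delta(p-\rho)}\to R[z^{-1}]$ with underlying class $1$.

The spectrum $R[z^{-1}]$ is the wedge of its weight components. Project onto the component of weight zero,
\[
R_0=\colim_j\Sigma^{-j\delta}D_j(S^\delta).
\]
This gives a map from the Thom spectrum $BC_p^{\,e\delta(p-\rho)}$ to $R_0$. Both spectra have their bottom cell in dimension $0$, and the map has degree one there.

Since $\delta$ is even, $\Sigma^{-j\delta}D_j(S^\delta)$ is the Thom spectrum of an oriented virtual bundle of rank zero over $B\Sigma_j$. Nakaoka's theorem \cite{Nak} says that $H_i(\Sigma_j)\to H_i(\Sigma_{j+1})$ is always injective, and is bijective for $j\ge 2i$. Hence the cofiber of $\Sigma^{-r\delta}D_r(S^\delta)\to R_0$ is $(n+1)$-connected. On the $(n+1)$-skeleton, our map therefore lifts to $\Sigma^{-r\delta}D_r(S^\delta)$, still with degree one on the bottom cell. Composing with $D_r(S^\delta)\to A$ and taking the adjoint gives $\nu$.
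\end{proof}

\subsection{Wreath Products}

\begin{prop}\label{prop:wreath}
If $G$ is $(\sigma,e)$-split, then $G\wr C_p$ is $(p\sigma+n,\ pe+2n+3)$-split.
\end{prop}

\begin{proof}
Choose $J\to BG^{\ad}$ and $h\colon S^{e\delta}\to J\wedge A$ as in the definition, and write $Q=EC_p^{(n)}$. The $E_\infty$ structure of $A$ gives a $C_p$-map
\[
h^{\wedge p}\colon S^{e\delta\rho}\longrightarrow J^{\wedge p}\wedge A .
\]
Combining it with $\nu$ and with the diagonal of $Q$, we get an $A$-linear $C_p$-map
\[
\varphi\colon Q_+\wedge S^{(pe+r)\delta}\wedge A\longrightarrow Q_+\wedge J^{\wedge p}\wedge A .
\]
The inclusion $Q\to EC_p^{(n+1)}$ is non-equivariantly null. So the underlying map of $\varphi$, followed by the collapse $Q_+\to S$, is that collapse multiplied by $x^r\,h^{\wedge p}$.

Let $J'=(Q_+\wedge J^{\wedge p})_{hC_p}$. Filtering by the cells of $Q$ shows that $J'$ is finite of dimension at most $p\sigma+n$. It maps to $B(G\wr C_p)^{\ad}$. Apply the map induced by $\varphi$ on homotopy orbits to the class $h_0$ of \eqref{eq:h0}, and call the result $h'\in A_*(J')$.

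By naturality of the transfer, the image of $\mathrm{tr}(h')$ in $A_*(J^{\wedge p})$ is
\[
\lambda_{C_p}(h_0)\cdot x^r\,h^{\wedge p}=x^{r+1}h^{\wedge p}.
\]
By \eqref{eq:wreath}, the image of $h'$ under $\lambda_{G\wr C_p}$ is $x^{pe+r+1}$.
\end{proof}

Let $\Pi_a=C_p\wr\dots\wr C_p$ be a Sylow $p$-subgroup of $\Sigma_{p^a}$. Iterating the proposition and summing geometric series gives the following.

\begin{cor}\label{cor:wreath}
If $G$ is $(\sigma,e)$-split, then $G\wr\Pi_a$ is $\big(p^a(\sigma+n),\ p^a(e+2n+3)\big)$-split. In particular, the cyclic group $C_{p^a}\subseteq\Pi_a$ is $(np^a,\,5np^a)$-split.
\end{cor}

\subsection{The Normalizer of a Maximal Torus}

\begin{prop}\label{prop:unitary}
Let $M=p^a$ and $H=\T\wr\Pi_a$. If $J$ is a finite spectrum of dimension less than $M^2$, then every composite $J\to BH^{\ad}\xrightarrow{\lambda_H}S$ is null.
\end{prop}

\begin{proof}
Embed $H$ in $G=U(M)$ as monomial matrices. The manifold $G/H$ is connected. It covers $G/(\T\wr\Sigma_M)$, which has Euler characteristic one. Its own Euler characteristic is therefore $\chi=[\Sigma_M:\Pi_a]$, which is prime to $p$.

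Let $t\colon S\to G/H_+$ be the $G$-equivariant Becker--Gottlieb transfer \cite[Chapter IV]{LMS}. Since $\pi_0(G/H_+)=\Z_{(p)}$, the underlying map of $t$ is $\chi$ times the inclusion of the base point. As $EG$ is a model for $EH$, precomposition with $t$ defines a map
\[
t^*\colon BH^{\ad}\simeq F(G/H_+,EG_+)^G\longrightarrow (EG_+)^G\simeq BG^{\ad}.
\]
Restricting to the trivial group shows that $\lambda_G\circ t^*=\chi\cdot\lambda_H$. Thus $\lambda_H$ factors through $BG^{\ad}$, whose cells all have dimension at least $\dim G=M^2$.
\end{proof}

\begin{thm}\label{thm:reduction}
If the circle is $(\sigma,c)$-split, then $x^N=0$ for $N=p(\sigma+n)(c+2n+3)$.
\end{thm}

\begin{proof}
Let $M=p^a$ be the least power of $p$ greater than $\sigma+n$, so that $M\le p(\sigma+n)$. By Corollary \ref{cor:wreath}, the class $x^{M(c+2n+3)}$ is in the image of the transfer for $\T\wr\Pi_a$, through a spectrum of dimension at most $M(\sigma+n)<M^2$. It vanishes by Proposition \ref{prop:unitary}.
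\end{proof}

\section{Splitting the Circle}\label{sec:circle}

We first find a representation $V$ of $\T$, with $V^\T=0$, whose Euler class is killed by a power of $x$. The isotropy groups of $S(V)$ are finite cyclic. We then use Corollary \ref{cor:wreath} to replace $V$ by a multiple of $L$, whose sphere is free.

\subsection{A Summand with a Vanishing Line}

Let $\ell\ge0$ be the least integer such that
\[
d=2(p-1)p^\ell\ \ge\ 2n+2 .
\]
Then $d\le4pn$. Put
\[
q=(p-1)(d+1)(d+2)/2 .
\]

Let $I=(p,v_1,v_2,\dots)$ and $\PP=BP_*BP/I=\F_p[t_1,t_2,\dots]$. The mod $p$ homology of a complex with even cells is a $\PP$-comodule. Consider the finite quotient Hopf algebra
\[
\BB=\F_p[t_1,\dots,t_\ell]\big/\big(t_1^{p^\ell},t_2^{p^{\ell-1}},\dots,t_\ell^{p}\big).
\]
Its dual contains the Milnor basis elements $P^s_t$ with $s+t\le\ell$. At $p=2$, the algebra dual to $\PP$ is the doubled Steenrod algebra, and this notation is read in the doubled sense.

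We use the following criterion \cite{AM,MP,MW}. A finite graded $\BB^\vee$-module is free if and only if it is free over $\F_p[P^s_t]/(P^s_t)^p$ whenever $s<t$ and $s+t\le\ell$.

\begin{lemma}\label{lem:smith}
There is an idempotent $\varepsilon\in\Z_{(p)}[\Sigma_q]$ such that
\begin{enumerate}
\item the coefficient $\varepsilon_1$ of the identity permutation is a unit, and
\item $\varepsilon H_*\big((\CP^{q-1})^q;\F_p\big)$ is a cofree $\BB$-comodule.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow Smith's construction. Consider the partition of $q$ with rows
\[
(p-1)(d+1),\ (p-1)d,\ \dots,\ p-1 .
\]
The hook lengths in its first column are $p-1,\,2p-1,\dots,(d+1)p-1$. Hence it is a $p$-core, and the product $\beta$ of all its hook lengths is prime to $p$. Let $\varepsilon$ be its Young symmetrizer divided by $\beta$. This is an idempotent with $\varepsilon_1=1/\beta$. The first column has length $d+1$, so $\varepsilon$ acts as zero on $U^{\otimes q}$ whenever $\dim U\le d$.

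For (2) we work in the cohomology ring $\F_p[u_1,\dots,u_q]/(u_1^q,\dots,u_q^q)$. Fix $\theta=P^s_t$ with $s<t$ and $s+t\le\ell$. Then
\[
\theta\big(u_1^{i_1}\cdots u_q^{i_q}\big)=\sum_{c_1+\dots+c_q=p^s}\ \prod_{k}\binom{i_k}{c_k}u_k^{\,i_k+c_k(p^t-1)} .
\]
Filter monomials by the sum of the least nonnegative residues of the $i_k$ modulo $p^s$. This filtration is stable under $\Sigma_q$. A term in which some $c_k$ equals $p^s$ preserves the sum. By Lucas' theorem, every other nonzero term lowers it. The associated graded module is therefore $\Lambda^{\otimes q}$, where $\Lambda=\F_p[u]/(u^q)$, and $\theta$ acts on it by the Leibniz rule.

Put $\kappa=p^s(p^t-1)$. On $\Lambda$, the operation $\theta$ sends $u^i$ to $u^{i+\kappa}$ times the coefficient of $p^s$ in the base $p$ expansion of $i$. Adding $\kappa$ lowers this digit by one modulo $p$. So the monomials fall into strings of length $p$, each spanning a free module, except for strings cut off at one of the two ends. Thus $\Lambda$ is the sum of a free module and a module $U$ of dimension at most $2(p-1)\kappa\le d$.

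It follows that $\Lambda^{\otimes q}$ is the sum of $U^{\otimes q}$ and a free module, compatibly with $\Sigma_q$. Since $\varepsilon$ kills $U^{\otimes q}$, its image is free over $\F_p[\theta]/\theta^p$. The same then holds before passing to the associated graded, and the criterion gives (2).
\end{proof}

\begin{lemma}\label{lem:line}
Let $W$ be a finite spectrum with even cells of dimension at least $-b_1$, such that $H_*(W;\F_p)$ is cofree over $\BB$. Let $Z$ be a finite spectrum with cells of dimension at least $-b_2$. Then
\[
\Ext^{s,t}_{BP_*BP}\big(BP_*,BP_*(W\wedge Z)\big)=0\qquad\text{for }\ t<ds-b_1-b_2 .
\]
\end{lemma}

\begin{proof}
We have $BP_*(W\wedge Z)=BP_*W\otimes_{BP_*}BP_*Z$. The quotients of its $I$-adic filtration are $\PP$-comodules of the form $H_*W\otimes N'$. They are cofree over $\BB$ and concentrated in degrees at least $-b_1-b_2$. The $\Ext$ groups in question are finitely generated over $\Z_{(p)}$. By the algebraic Novikov spectral sequence \cite[Chapter 4]{Rav86}, it is thus enough to prove the following: if a $\PP$-comodule $N$ is cofree over $\BB$ and concentrated in degrees at least $-b$, then $\Ext^{s,t}_\PP(\F_p,N)=0$ for $t<ds-b$.

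This is clear for $s=0$. Let $D=\PP\,\square_\BB\,\F_p$. The quotient $\overline D=D/\F_p$ is concentrated in degrees at least $d$. By change of rings, $\Ext^s_\PP(\F_p,D\otimes N)=\Ext^s_\BB(\F_p,N)=0$ for $s>0$. Hence, for $s>0$, the connecting map
\[
\Ext^{s-1,t}_\PP(\F_p,\overline D\otimes N)\longrightarrow\Ext^{s,t}_\PP(\F_p,N)
\]
is surjective. The comodule $\overline D\otimes N$ is again cofree over $\BB$, and we conclude by induction on $s$.
\end{proof}

\subsection{The Euler Class Relation}

For a nonzero integer $m$, let $m_p$ be the largest power of $p$ dividing $m$. Define
\begin{equation}\label{eq:VK}
V=\bigoplus_{\substack{0\le i,j<q\\ i\ne j}}L^{j-i},\qquad
K=n\sum_{\substack{0\le i,j<q\\ i\ne j}}(j-i)_p,\qquad
E=S\big((K+1)L\big).
\end{equation}
The sphere $E$ is a free $\T$-complex with orbit space $\CP^K$. We work in the equivariant cohomology ring $A^\star_\T(E)$, graded by representations. It contains the constant class $x$ and the Euler classes.

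\begin{prop}\label{prop:euler}
We have $x^{K+1}a_V=0$ in $A^\star_\T(E)$.
\end{prop}

\begin{proof}
Let $Y$ be the projective space of $L^0\oplus L^1\oplus\dots\oplus L^{q-1}$. The diagonal action of $\T$ on $Y^q$ commutes with the permutation action of $\Sigma_q$. The point $y=([L^0],\dots,[L^{q-1}])$ is fixed by $\T$, has trivial stabilizer in $\Sigma_q$, and has tangent representation $V$.

Let $\iota\colon S\to Y^q_+$ be the inclusion of $y$. Let $\pi\colon Y^q_+\to S^V$ be the collapse onto a $\T$-invariant disc around $y$ containing no other point of its $\Sigma_q$-orbit. Then $\pi\iota=a_V$, and $\pi\gamma\iota$ is null for every permutation $\gamma\neq1$. Therefore
\begin{equation}\label{eq:loc}
\pi\circ\varepsilon\circ\iota=\varepsilon_1\,a_V .
\end{equation}

The spectrum $F(E_+,Y^q_+)^\T$ has a $\Sigma_q$-invariant filtration with quotients $\Sigma^{-2k}Y^q_+$ for $0\le k\le K$. Let $W$ be the summand cut out by $\varepsilon$. It has even cells of dimension at least $-2K$. Its homology is an iterated extension of cofree $\BB$-comodules by Lemma \ref{lem:smith}, so it is cofree. The map $\varepsilon\iota$ defines a class in $\pi_0W$.

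Put $c=K+1$. The map $g$, viewed in $\pi_0$ of the dual spectrum $DX$, has positive Adams--Novikov filtration. Hence
\[
g^{\wedge c}\wedge\varepsilon\iota\ \in\ \pi_0\big((DX)^{\wedge c}\wedge W\big)
\]
has filtration at least $c$. By Lemma \ref{lem:line}, the $E_2$-page for this finite spectrum vanishes in stem zero and filtration $s$ whenever $(d-1)s>2K+cn$. This holds for all $s\ge c$, since $d-1\ge2n+1$ and $(n+1)c>2K$. The class is therefore zero.

Since $x^c$ is in the image of $g^{\wedge c}$, we get $x^c\cdot\varepsilon\iota=0$ in $A_*(W)$. Now apply $\pi$ and use \eqref{eq:loc}.
\end{proof}

\subsection{From Cyclic Groups to the Circle}

\begin{lemma}\label{lem:divide}
Let $m\ne0$, and put $k=nm_p$. In $A^\star_\T(E)$, the class $x^{10k(K+1)}a_L^{k}$ is a multiple of $a_{L^m}$.
\end{lemma}

\begin{proof}
We have $S(L^m)=\T/C_{|m|}$. By the cofiber sequence defining $a_{L^m}$, it suffices to show that the class restricts to zero in $A^\star_{C_{|m|}}(E)$. Since $A$ is $p$-local, this group injects into $A^\star_C(E)$, where $C$ is the cyclic group of order $m_p$.

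By Corollary \ref{cor:wreath}, $C$ is $(k,5k)$-split. So there is a class
\[
h\in A_*\big(EC^{(k)}/C\big)\cong\pi_*\big(EC^{(k)}_+\wedge A\big)^C
\]
whose transfer is $x^{5k}$. Collapsing $EC^{(k)}$ to a point turns $h$ into a class $v\in A^*(BC)$ whose restriction to a point is $x^{5k}$. The composite
\[
EC^{(k)}_+\longrightarrow S^0\longrightarrow S^{kL}
\]
is equivariantly null, because $EC^{(k)}$ is a free complex of dimension $k<2k$. Thus $a_L^k\,v=0$.

The class $x^{5k}-v$ restricts to zero on a point of the connected complex $E/C$, which has dimension $2K+1$. Hence $(x^{5k}-v)^{2K+2}=0$ in $A^*(E/C)$. Expanding this power shows that $x^{10k(K+1)}$ is a multiple of $v$, and so it is killed by $a_L^k$.
\end{proof}

\begin{thm}\label{thm:circle}
The circle is $(2K+1,c)$-split, where $c=(10K+1)(K+1)$.
\end{thm}

\begin{proof}
Multiply together the relations of Lemma \ref{lem:divide} for all the characters occurring in $V$. By \eqref{eq:VK} the integers $k$ add up to $K$, so $x^{10K(K+1)}a_L^K$ is a multiple of $a_V$. Proposition \ref{prop:euler} then gives
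\begin{equation}\label{eq:free}
x^c\,a_L^K=0\qquad\text{in } A^\star_\T(E).
\end{equation}

It remains to translate this into a statement about the transfer. Let $Z=F(E_+,S^{KL})^\T$. This finite spectrum has one cell in each of the dimensions $0,2,\dots,2K$. The class $a_L^K$ generates $\pi_0Z\cong\Z_{(p)}$, because its Hurewicz image is the generator $c_1^K$ of $H^{2K}(\CP^K)$. Equation \eqref{eq:free} says that $x^c$ kills this generator in $A_*(Z)$.

Atiyah duality gives $D(E_+)\simeq E_+\wedge S^{1-(K+1)L}$, and so $Z\simeq(E_+\wedge S^{1-L})^\T$. Smash the cofiber sequence $S^0\to D(\T_+)\to S^{1-L}$ with $E_+$ and take fixed points. We obtain a cofiber sequence
\[
(E_+)^\T\longrightarrow E_+\longrightarrow Z,
\]
whose first map is restriction to the trivial group. Here $(E_+)^\T\simeq\Sigma\CP^K_+$ has cells in dimensions $1,3,\dots,2K+1$. In particular, the class of a point in $\pi_0(E_+)$ maps to a generator of $\pi_0Z$.

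It follows that $x^c$ times the class of a point lifts to $A_*\big((E_+)^\T\big)$. The composite $(E_+)^\T\to E_+\to S$ is the restriction of $\lambda_\T$ along $(E_+)^\T\to(E\T_+)^\T$, and it sends this lift to $x^c$.
\end{proof}

\section{The Polynomial Bound}\label{sec:final}

\subsection{The Classical Statements}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose first that $x$ has even degree. By \eqref{eq:VK} we have $K\ge2n\ge2$. Theorems \ref{thm:reduction} and \ref{thm:circle} show that $x^N=0$ for
\[
N=p\,(2K+1+n)\big((10K+1)(K+1)+2n+3\big)\le p\cdot3K\cdot18K^2=54\,pK^3 .
\]
If $x$ has odd degree, then $x^2$ is also in the image of $g_*$. So $x^{108pK^3}=0$ in all cases.

We now estimate $K$. For each $i$ there are at most $q/p^i$ multiples of $p^i$ between $1$ and $q-1$. Hence $\sum_{m=1}^{q-1}m_p\le q(1+\log_pq)$, and
\[
K\le2nq^2(1+\log_pq).
\]
Since $d\le4pn$ we have $q\le13p^3n^2$, and therefore $1+\log_pq\le8+2\log_2n$. It follows that
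\[
108\,pK^3\le C_0\,p^{19}n^{15}(1+\log n)^3
\]
for an absolute constant $C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A class $x\in\pi_nS_{(p)}$ with $n>0$ is torsion, so it maps to zero in $\pi_nMU_{(p)}$. Apply Theorem \ref{thm:general} with $X=S^n$, $g=x$ and $A=S_{(p)}$.

An integral class $x\in\pi_nS$ is the sum of its primary components, and components at different primes multiply to zero. The $p$-primary component vanishes unless $2p-3\le n$, so only primes $p\le2n$ occur. For these primes, $N_p(n)\le C_1n^{35}$ with $C_1$ independent of $p$ and $n$.
\end{proof}

\begin{remark}\label{rem:loss}
Most of the exponent comes from Section \ref{sec:circle}. At a fixed prime, Smith's idempotent needs $q=O(n^2)$ letters, which gives $K=O(n^5\log n)$, and the final bound is $O(K^3)$. If $x\in\pi_nS_{(p)}$ is itself in the image of the circle transfer, then the circle is $(n,1)$-split. Theorem \ref{thm:reduction}, applied to $x$ or $x^2$, then gives $x^{8pn(n+2)}=0$.
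\end{remark}

\begin{remark}
Two features of Theorem \ref{thm:general} are essential to the proof. The map $g$ is defined on a suspension spectrum, so that the Kahn--Priddy theorem applies. The class $x$ lies in an $E_\infty$ ring, so that it has extended powers. We therefore make no claim about products of distinct elements, or about the $MU$-Hurewicz kernel of an arbitrary ring spectrum.
\end{remark}

\subsection{The Motivic Statement}

\begin{proof}[Proof of Corollary \ref{cor:motivic}]
Betti realization is multiplicative and sends $\tau$ to $1$. For $s>0$ and $w'\le0$, it induces an isomorphism from the $p$-complete group $\pi_{s,w'}$ to the $p$-primary part of $\pi_sS$; see \cite{GI} for $p=2$ and \cite{Pst} for all primes.

By Morel's connectivity theorem, $b=0$ unless $w\le n$. In that case $\tau^{nN}b^N$ has stem $nN>0$ and weight $N(w-n)\le0$. Its realization is the $N$-th power of a class in $\pi_nS_{(p)}$, which vanishes by Theorem \ref{thm:main}. Hence $\tau^{nN}b^N=0$.
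\end{proof}

In terms of the ring $\pi_{*,*}C\tau$, this has the following meaning. Let $\bar b$ be a permanent cycle of stem $n>0$ on the Adams--Novikov $E_2$-page. The element $\bar b$ need not be nilpotent, but its power $\bar b^{\,N_p(n)}$ is either zero or the target of a differential.

\begin{thebibliography}{BMMS}
\bibitem[AM]{AM} J. F. Adams and H. R. Margolis, \emph{Modules over the Steenrod algebra}, Topology 10 (1971).
\bibitem[BG]{BG} J. C. Becker and D. H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology 14 (1975).
\bibitem[BMMS]{BMMS} R. R. Bruner, J. P. May, J. E. McClure and M. Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.
\bibitem[Bur]{Bur} R. Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A. Senger, arXiv:2203.00670.
\bibitem[CM]{CM} D. Clausen and A. Mathew, \emph{A short proof of telescopic Tate vanishing}, Proc. Amer. Math. Soc. 145 (2017).
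\bibitem[DHS]{DHS} E. S. Devinatz, M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988).
\bibitem[Ghe]{Ghe} B. Gheorghe, \emph{The motivic cofiber of $\tau$}, Doc. Math. 23 (2018); arXiv:1701.04877.
\bibitem[GI]{GI} B. Gheorghe and D. C. Isaksen, \emph{The structure of motivic homotopy groups}, Bol. Soc. Mat. Mex. 23 (2017).
\bibitem[GWX]{GWX} B. Gheorghe, G. Wang and Z. Xu, \emph{The special fiber of the motivic deformation of the stable homotopy category is algebraic}, Acta Math. 226 (2021).
\bibitem[HS]{HS} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).
\bibitem[KP]{KP} D. S. Kahn and S. B. Priddy, \emph{The transfer and stable homotopy theory}, Math. Proc. Cambridge Philos. Soc. 83 (1978).
\bibitem[Kuh]{Kuhn} N. J. Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. 157 (2004).
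\bibitem[KL]{KL} N. J. Kuhn and C. J. R. Lloyd, \emph{Chromatic fixed point theory and the Balmer spectrum for extraspecial 2-groups}, Amer. J. Math. 146 (2024).
\bibitem[LMS]{LMS} L. G. Lewis, J. P. May and M. Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.
\bibitem[MNN]{MNN} A. Mathew, N. Naumann and J. Noel, \emph{On a nilpotence conjecture of J. P. May}, J. Topol. 8 (2015).
\bibitem[MW]{MW} H. Miller and C. Wilkerson, \emph{Vanishing lines for modules over the Steenrod algebra}, J. Pure Appl. Algebra 22 (1981).
\bibitem[MP]{MP} J. C. Moore and F. P. Peterson, \emph{Modules over the Steenrod algebra}, J. Pure Appl. Algebra 3 (1973).
\bibitem[Nak]{Nak} M. Nakaoka, \emph{Decomposition theorem for homology groups of symmetric groups}, Ann. of Math. 71 (1960).
\bibitem[Nis]{Nis} G. Nishida, \emph{The nilpotency of elements of the stable homotopy groups of spheres}, J. Math. Soc. Japan 25 (1973).
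\bibitem[Pst]{Pst} P. Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023); arXiv:1803.01804.
\bibitem[Rav86]{Rav86} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.
\bibitem[Rav92]{Rav92} D. C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton University Press, 1992.
\end{thebibliography}

\end{document}
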